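# The extrinsic Penrose inequality in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huisken conjectured, and Eichmair and Koerber proved, that a mean-convex asymptotically flat support surface in $\mathbb R^3$ with outermost free boundary minimal surface $D$ has exterior mass $m\ge\sqrt{|D|/\pi}$. We prove the sharp inequality $m\ge(|D|/\omega_n)^{(n-1)/n}$ in $\mathbb R^{n+1}$ for every $n\ge2$, with equality only for the half-catenoid. We also prove a version that requires no horizon and allows arbitrary topology and arbitrary additional ends. The Gauss–Bonnet theorem is replaced by a $P$-function refinement of the Heintze–Karcher inequality, which holds on singular capillary minimizers.

## 1. Introduction

### 1.1. Previous results

Volkmann [V] introduced the exterior mass $m$ of an asymptotically flat support surface in $\mathbb R^3$. He recorded Huisken's conjecture $m\ge\sqrt{|D|/\pi}$ and proved it for certain graphs. Koerber [K] proved $m\ge\sqrt{|D|/(2\pi)}$ for connected $D$.

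The best previous results are the following. Eichmair and Koerber [EK2] proved the conjecture, with rigidity. Caiyan Li [Li] then removed the horizon, for surfaces of genus zero with finitely many ends, replacing $|D|$ by the least area separating the flat end from the others. Both results concern $\mathbb R^3$, and both rest on the Gauss–Bonnet theorem for minimal capillary surfaces.

In higher dimensions there are intrinsic results: the positive mass theorem for half-spaces [ABL], the Riemannian Penrose inequality for half-spaces of dimension at most seven [EK1], and the Riemannian Penrose inequality in all dimensions [BZ]. As explained in [EK2], the intrinsic route misses the sharp extrinsic constant already in $\mathbb R^3$. To my knowledge, the sharp extrinsic inequality was not known in $\mathbb R^{n+1}$ for any $n\ge3$.

### 1.2. Results

Let $n\ge2$. Write $x=(y,z)\in\mathbb R^n\times\mathbb R$ and $e=(0,1)$, and let $\omega_n$ be the volume of the unit $n$-ball. We write $|\cdot|$ for Hausdorff measure of the appropriate dimension and $P(G;M)$ for the perimeter of $G$ in $M$.

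Let $S\subset\mathbb R^{n+1}$ be a smooth, connected, properly embedded hypersurface without boundary. Let $M$ be one of the two components of its complement, $N$ the unit normal pointing into $M$, and $H=-\operatorname{div}_SN$.

We assume that $M$ has a **flat end**: there are $R_0>0$ and $\psi\in C^\infty(\mathbb R^n)$, with $\nabla\psi\to0$ at infinity, such that
$$\mathcal E=\{z>\psi(y)\}\setminus\overline B_{R_0}$$
is a component of $M\setminus\overline B_{R_0}$. Put $S_\infty=\{z=\psi(y)\}\setminus\overline B_{R_0}$.

An **exterior region** is an open set $\Omega$ with $\mathcal E\subset\Omega\subset M$ such that $D=\overline{M\cap\partial\Omega}$ is compact and one of the following holds.

**(a)** Either $D$ is empty, or it is a smooth embedded minimal hypersurface that has $\Omega$ on one side and meets $S$ orthogonally along $\partial D=D\cap S$. Moreover, $H\ge0$ on $S\cap\overline\Omega$.

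**(b)** $\Omega$ minimizes $P(\,\cdot\,;M)$ in some ball about each point of $D$, so $D$ may be singular. Moreover, $H\ge0$ on a neighbourhood of $S\cap\overline\Omega$ in $S$.

In particular, $\Omega=M$ is allowed when $H\ge0$ on $S$. The **exterior mass** is
$$m=\lim_{r\to\infty}\frac1{n\omega_n}\int_{|y|=r}\frac{\partial_r\psi}{\sqrt{1+|\nabla\psi|^2}}\in(-\infty,\infty].$$
The limit exists because $H=\operatorname{div}\big(\nabla\psi/\sqrt{1+|\nabla\psi|^2}\big)\ge0$ on $S_\infty$. Under the decay assumptions of [EK2], it is the mass used there.

Let $\mathcal G$ be the class of sets $G\subset\Omega$ of locally finite perimeter with $G\,\triangle\,\mathcal E$ bounded. The **least enclosing area** is
$$\alpha=\inf_{G\in\mathcal G}P(G;M).$$

For $m>0$, let $\mathcal C_m$ be the $n$-dimensional catenoid about the $z$-axis with neck $\{z=0,\ |y|^{n-1}=m\}$. Its upper half $\mathcal C_m^+$ has mass $m$. Let $\mathcal R_m$ be the open region above $\mathcal C_m^+$ and the flat disc spanning its neck.

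**Theorem 1.** *For every $n\ge2$ and every exterior region,*
$$m\ge\Big(\frac{\alpha}{\omega_n}\Big)^{\frac{n-1}{n}}.$$
*If equality holds and $\alpha=0$, then $S$ is a hyperplane. If equality holds and $\alpha>0$, then after a translation $\mathcal C_m^+\subset S$ and $\mathcal R_m\subset\Omega$.*

Call a nonempty $D$ **outermost** if $\Omega$ is connected, $\Omega\setminus\mathcal E$ is bounded, and every compact free boundary minimal hypersurface in $\overline\Omega$ is contained in $D$. Here minimal hypersurfaces may have a closed singular set of dimension at most $n-7$, which is empty for $n\le6$.

**Theorem 2.** *If $D$ is outermost, connected or not, then*
$$m\ge\Big(\frac{|D|}{\omega_n}\Big)^{\frac{n-1}{n}},$$
*with equality if and only if $\Omega$ is a translate of $\mathcal R_m$ and $D$ is its neck disc.*

Both theorems are new for all $n\ge3$. For $n=2$, they remove the topological hypotheses of [Li] and the decay rates assumed in [EK2, Li].

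When $S$ is minimal, Theorem 1 with $\Omega=M$ says that the flux $n\omega_nm$ of the end is at least $n\omega_n^{1/n}\alpha^{(n-1)/n}$. By analyticity, equality forces $S$ to be a hyperplane or a catenoid.

### 1.3. Method

We follow Eichmair and Koerber in minimizing a capillary energy and varying the contact angle. Their scheme is related to Bray's isoperimetric profile method [B]. The second variation on a capillary hypersurface $\Sigma$ contains the mean curvature $k$ of $\partial\Sigma$ in $\Sigma$. For $n=2$, the integral of $k$ is controlled by Gauss–Bonnet. This control is unavailable for $n\ge3$.

The way around this comes from Lai's work on overdetermined problems for maximal graphs [La]. His planar proof ends with the turning-angle formula. In higher dimensions he combines a flux identity and the Heintze–Karcher inequality with a function of the gradient. That function is subharmonic by the refined Kato inequality, and its normal derivative records the mean curvature of the boundary.

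We carry this mechanism into the second variation. Let $-\Delta u=1$ on $\Sigma$ with $u=0$ on $\partial\Sigma$, and take as normal speed
$$f=\sqrt{|\nabla u|^2+\tfrac2nu},$$
the square root of Weinberger's $P$-function [W]. The flux identity gives $\int_{\partial\Sigma}f=|\Sigma|$. The Reilly–Ros proof of the Heintze–Karcher inequality [Re, Ro] discards a trace-free Hessian term, and by a Kato inequality that term absorbs $|\nabla f|^2$. Testing stability with the length of a gradient goes back to Schoen and Yau [SY].

Two further difficulties arise in higher dimensions. Minimizers may be singular on $S$; we handle this with a barrier for $u$ supplied by $H\ge0$. Also, the half-space theorem used in [EK2] fails for $n\ge3$; Lemmas 3 and 9 take its place.

## 2. Capillary minimizers

We use standard facts about sets of finite perimeter [M]. Such sets are identified up to null sets. A locally minimizing set $G$, including $\Omega$ in case (b), is represented by the open set of $x\in M$ with $|B_r(x)\setminus G|=0$ for some $r>0$.

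Euclidean derivatives are written $\bar\nabla$ and $\bar\Delta$. Let $d$ be the signed distance to $S$, positive in $M$. On $\overline M$, near any compact part of $S$,
$$\bar\Delta d=-\sum_i\frac{\kappa_i}{1-d\kappa_i}\le-H, \tag{1}$$
where $H$ and the principal curvatures $\kappa_i$ are evaluated at the nearest point of $S$.

Let $T(G)\subset S$ be the trace of $G\subset M$. For $G\in\mathcal G$ and $\sigma\in[0,1)$, put
$$\tau(G)=\int_S\big(1_{T(G)}-1_{S_\infty}\big),\qquad J_\sigma(G)=P(G;M)+\sigma\tau(G),\qquad s=\sqrt{1-\sigma^2}.$$
A *minimizer* always means a minimizer in $\mathcal G$.

We will use the following comparison. Let $F\subset F'\subset M$ have locally finite perimeter, with $U=F'\setminus F$ bounded. Then the difference $J_\sigma(F)-J_\sigma(F')$ is well defined. For a smooth unit vector field $X$ near $\overline U$, set
$$I=\int_U\operatorname{div}X+\int_{T(U)}(X\cdot N-\sigma).$$
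The divergence theorem on $U$ gives
$$J_\sigma(F)-J_\sigma(F')\le I\quad\text{if $X$ is the inner normal of $F$ on }M\cap\partial^*F\setminus\partial^*F', \tag{2}$$
$$J_\sigma(F)-J_\sigma(F')\ge I\quad\text{if $X$ is the inner normal of $F'$ on }M\cap\partial^*F'\setminus\partial^*F. \tag{3}$$

**Lemma 3.** *$J_\sigma$ has a minimizer for each $\sigma\in(0,1)$. So does $J_0$ if $\Omega\setminus\mathcal E$ is bounded.*

*Proof.* Let $\varphi=z+\delta|x|$ with $0<\delta<(1-\sigma)/4$, and let $X=\bar\nabla\varphi/|\bar\nabla\varphi|$. Then $|X-e|\le2\delta$, and $\operatorname{div}X\ge0$ because $\varphi$ is convex.

Put $V=\mathcal E\cap\{\varphi>t\}$, with $t$ so large that $\overline V$ misses $\overline B_{R_0}$ and $X\cdot N\ge\sigma$ on $T(V)$. The set $\mathcal E\setminus V$ is bounded, since $\psi=o(|y|)$. By (3), $J_\sigma(G\cup V)\le J_\sigma(G)$ for all $G\in\mathcal G$. It therefore suffices to consider the classes
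$$\mathcal G_R=\{G\in\mathcal G:V\subset G\subset\mathcal E\cup B_R\}.$$
On $\mathcal G_R$, the energy equals $(1-\sigma)P(G;M)+\sigma P(G;B)$ plus a constant, for a fixed large ball $B$. The direct method gives a set $G$ of least energy in $\mathcal G_R$. This finishes the proof if $\Omega\setminus\mathcal E$ is bounded.

In general we argue as in [Li]. For $r>R_0$, let $F_r=G\setminus(\mathcal E\cup B_r)$ and $w(r)=|F_r|$. Comparing $G$ with $G\setminus F_r$ and using the isoperimetric inequality gives, for almost every $r$,
$$c_nw^{n/(n+1)}\le P(F_r;\mathbb R^{n+1})\le(1+\sigma^{-1})(-w').$$
Since $-w'\le|\partial B_r|$, this bounds $w(R_0+1)$ independently of $R$. Integrating the differential inequality then gives $w(R_1)=0$ for some $R_1$ independent of $R$. So the least energy in $\mathcal G_{R_1}$ is the least energy in $\mathcal G$. ∎

**Lemma 4.** *A minimizer $G$ also minimizes $J_\sigma$ in a small ball about each point of $\overline\Omega$ without the constraint $G\subset\Omega$. If $\sigma>0$, then $H\ge0$ on a neighbourhood of $S\cap\overline G$ in $S$.*

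*Proof.* Away from $D$ the constraint is vacuous. We claim that each $p\in D$ is the centre of a ball $B$ such that
$$P(\Omega;M\cap B)\le P(F';M\cap B)\quad\text{whenever }\Omega\subset F'\subset M,\ F'\setminus\Omega\Subset B. \tag{4}$$
In case (b) this is assumed.

In case (a), extend $D$ smoothly across $S$ near $p$. Let $w$ be the signed distance to the extension, positive on the side of $\Omega$. Near $p$, minimality and orthogonality give $|\bar\Delta w|\le C|w|$ on $\overline M$ and $|\bar\nabla w\cdot N|\le C|w|$ on $S$. Choose a smooth field $Y\perp\bar\nabla w$ with $\operatorname{div}Y-|Y|^2>C$ at $p$ and, if $p\in S$, with $Y\cdot N>C$ at $p$. The unit field $X=\sqrt{1-w^2|Y|^2}\,\bar\nabla w+wY$ satisfies
$$\operatorname{div}X=\bar\Delta w+w(\operatorname{div}Y-|Y|^2)+O(w^2),\qquad X\cdot N=\bar\nabla w\cdot N+wY\cdot N+O(w^2).$$
Near $p$, both are nonpositive where $w\le0$. So (2), with $\sigma=0$, gives (4).

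Now let $F\subset M$ with $F\triangle G\Subset B$. Submodularity of perimeter and (4), applied to $F'=F\cup\Omega$, give $P(F\cap\Omega;M)\le P(F;M)$. Also $\tau(F\cap\Omega)\le\tau(F)$. Hence $J_\sigma(G)\le J_\sigma(F\cap\Omega)\le J_\sigma(F)$.

The second assertion is immediate in case (b). In case (a) it suffices to show that $\overline G\cap\partial D=\emptyset$. For $p\in\partial D$, put
$$\varphi=w+\sigma d-\Lambda d^2+|x-p|^2,\qquad X=\bar\nabla\varphi/|\bar\nabla\varphi|.$$
At $p$ we have $X\cdot N=\sigma/\sqrt{1+\sigma^2}<\sigma$, and $\operatorname{div}X<0$ if $\Lambda$ is large. Choose $r$ so small that both strict inequalities hold in $B_r(p)$ and $\varphi\ge|x-p|^2$ on $\overline\Omega\cap\overline B_r(p)$. Let $V=M\cap B_r(p)\cap\{\varphi<r^2/4\}$. By (2), $J_\sigma(G\setminus V)<J_\sigma(G)$ unless $|G\cap V|=0$. Thus $p\notin\overline G$. ∎

**Regularity.** By Lemma 4, the local regularity theory applies to a minimizer $G$. We use interior regularity [M] and the boundary regularity of De Philippis–Maggi [DM] and Chodosh–Edelen–Li [CEL, Theorem 1.1]. These results give a decomposition of the compact set
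$$\overline{M\cap\partial G}=\overline\Sigma=\Sigma\sqcup Z$$
with the following properties.

- $\Sigma$ is a smooth minimal hypersurface with boundary $\Gamma=\Sigma\cap S$. Its unit normal $\nu$ pointing into $G$ satisfies Young's law $\nu\cdot N=\sigma$ on $\Gamma$.
- $Z$ is compact, $\dim(Z\setminus S)\le n-7$, and $\dim(Z\cap S)\le n-4$. If $\sigma=0$, then $\dim Z\le n-7$ (see also [Gr]). A negative bound means that the set is empty.

Comparison with $G\setminus B_r(p)$ gives
$$|\Sigma\cap B_r(p)|\le C_nr^n\quad\text{for all }p,r. \tag{5}$$

The set $T=(S\cap\overline G)\setminus\overline\Sigma$ represents $T(G)$. It is open and closed in $S\setminus\overline\Sigma$, and it lies on exactly one side of $\Gamma$. Let $\mu$ be the outer conormal of $\Gamma$ in $\Sigma$, and let $\xi$ be the conormal of $\Gamma$ in $S$ pointing into $T$. Then
$$N=\sigma\nu-s\mu,\qquad\xi=\sigma\mu+s\nu. \tag{6}$$

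**Lemma 5.** *Let $G_0$ and $G$ minimize $J_{\sigma_0}$ and $J_\sigma$, where $\sigma_0<\sigma$. Then $|T(G)\setminus T(G_0)|=0$, and $G\cap G_0$ minimizes $J_\sigma$.*

*Proof.* Both claims follow from minimality and the submodularity inequality
$$J_\sigma(G\cap G_0)+J_{\sigma_0}(G\cup G_0)\le J_\sigma(G)+J_{\sigma_0}(G_0)-(\sigma-\sigma_0)|T(G)\setminus T(G_0)|.\qquad∎$$

**Second variation.** Let $0\le\phi\in C_c^\infty(\Sigma)$; the support may meet $\Gamma$. Choose a vector field $X$ that is compactly supported away from $Z$, is tangent to $S$, and has $X\cdot\nu=\phi$ on $\Sigma$. Let $G^t$ be the image of $G$ under its flow. Since $X$ points weakly into $G$, we have $G^t\subset G$, and so $G^t\in\mathcal G$, for $t\ge0$.

The capillary variation formulas [RS] give
$$\tau(G^t)=\tau(G)-\frac ts\int_\Gamma\phi+O(t^2),\qquad J_\sigma(G^t)=J_\sigma(G)+\frac{t^2}2Q(\phi)+o(t^2), \tag{7}$$
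where, with $A=\bar\nabla\nu$ on $\Sigma$ and $\mathrm{II}=-\bar\nabla N$ on $S$,
$$Q(\phi)=\int_\Sigma\big(|\nabla\phi|^2-|A|^2\phi^2\big)-\frac1s\int_\Gamma\big(\mathrm{II}(\xi,\xi)+\sigma A(\mu,\mu)\big)\phi^2.$$
Put $k=\operatorname{div}_\Gamma\mu$. By (6) and $\operatorname{tr}A=0$,
$$H=\mathrm{II}(\xi,\xi)-\operatorname{div}_\Gamma N=\mathrm{II}(\xi,\xi)+\sigma A(\mu,\mu)+sk.$$
Therefore
$$Q(\phi)=\int_\Sigma\big(|\nabla\phi|^2-|A|^2\phi^2\big)+\int_\Gamma\Big(k-\frac Hs\Big)\phi^2. \tag{8}$$

## 3. The $P$-function estimate

Fix $\sigma\in(0,1)$ and a minimizer with $\Sigma\ne\emptyset$. Put $\Sigma^\circ=\Sigma\setminus\Gamma$, and let $H^1_0$ be the closure of $C_c^\infty(\Sigma^\circ)$ in $H^1(\Sigma)$. Choose $R$ with $\overline\Sigma\subset B_R$. Integrating $\Delta|x|^2=2n$ against $\phi^2$ gives the Poincaré inequality $\|\phi\|_2\le\frac{2R}n\|\nabla\phi\|_2$ on $H_0^1$.

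Hence there is a unique $u\in H_0^1$ with $-\Delta u=1$. It is smooth on $\Sigma$, zero on $\Gamma$, and positive on $\Sigma^\circ$. Define the deficit
$$\Theta=\frac1{4n}\int_\Sigma\Big|\nabla^2u+\frac1n\mathrm{Id}\Big|^2+\frac1n\int_\Sigma|A|^2\Big(|\nabla u|^2+\frac2nu\Big)+\frac1s\int_\Gamma H|\nabla u|^2\in[0,\infty].$$

**Proposition 6.** *There are functions $0\le\phi_i\in C_c^\infty(\Sigma)$ with*
$$\int_\Gamma\phi_i\to|\Sigma|,\qquad\limsup_{i\to\infty}Q(\phi_i)\le\frac{n-1}n|\Sigma|-\Theta.$$
*In particular, $\Gamma\neq\emptyset$.*

*Proof.* Fix $g\in C_c^\infty(\Sigma^\circ)$ with $0\le g\le1$. Let $v\in H_0^1$ solve $-\Delta v=g$. It is nonnegative, smooth on $\Sigma$, and zero on $\Gamma$. Put
$$f=\sqrt{|\nabla v|^2+\tfrac2nv},\qquad L=\nabla^2v+\tfrac gn\mathrm{Id}.$$
The tensor $L$ is trace-free. In Steps 1–3, constants may depend on $g$.

*Step 1: $0\le v\le Cd$.* Exhaust $\Sigma^\circ$ by smooth relatively compact open sets. The Dirichlet solutions $v_j$ of $-\Delta v_j=g$ on these sets converge to $v$ in $H_0^1$. The maximum principle gives $0\le v_j\le(R^2-|x|^2)/(2n)$.

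By (1) and Lemma 4, there is $\delta>0$ such that $\bar\Delta d\le0$ and $g=0$ on $\Sigma\cap\{d\le\delta\}$. We have $\bar\nabla^2d(\bar\nabla d,\cdot)=0$, and the component of $\nu$ orthogonal to $\bar\nabla d$ has length $|\nabla d|$. So on this set, for some $C_1>0$,
$$\Delta d=\bar\Delta d-\bar\nabla^2d(\nu,\nu)\le C_1|\nabla d|^2.$$
Thus $1-e^{-C_1d}$ is superharmonic there. The maximum principle gives $v_j\le C(1-e^{-C_1d})$ with $C$ independent of $j$. This proves the claim.

*Step 2: cutoffs.* For a Lipschitz function $\zeta$ on $\mathbb R^{n+1}$, testing the equation with $\zeta^2v$ gives
$$\int\zeta^2|\nabla v|^2\le4\int v^2|\nabla\zeta|^2+2\int\zeta^2v.$$
By (5) and Step 1, for $r\le1$,
$$\int_{\Sigma\cap B_r(p)}f^2\le Cr^{n-2}\ \text{ for all }p,\qquad\int_{\Sigma\cap B_r(p)}f^2\le Cr^n\ \text{ for }p\in S. \tag{9}$$

Let $\varepsilon>0$ be small. Cover $Z\cap S$ by finitely many open balls centred on it, with radii less than $\varepsilon$ and $\sum r_j^{n-2}<\varepsilon$. The uncovered part of $Z$ is compact and has dimension at most $n-7$. Cover it in the same way with $\sum r_j^{n-4}<\varepsilon$.

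For each ball, take a $(1/r_j)$-Lipschitz function with values in $[0,1]$ that vanishes on the ball and equals $1$ outside its double. Let $\eta=\eta_\varepsilon$ be the minimum of these functions, or $\eta=1$ if $Z=\emptyset$. Then $\eta|_\Sigma$ has compact support. On any compact subset of $\Sigma$, it equals $1$ once $\varepsilon$ is small. By (9),
$$\int_\Sigma f^2|\nabla\eta|^2\le C\varepsilon. \tag{10}$$

*Step 3: the computation.* A trace-free symmetric endomorphism $E$ of $\mathbb R^n$ satisfies $|Ew|^2\le\frac{n-1}n|E|^2|w|^2$. Where $f>0$, we have
$$f\nabla f=L\nabla v+\frac{1-g}n\nabla v,\qquad|\nabla v|\le f.$$
Hence $|\nabla f|\le\sqrt{\frac{n-1}n}\,|L|+\frac{1-g}n$. It follows that $f$ is locally Lipschitz on $\Sigma$ and that, almost everywhere,
$$|\nabla f|^2\le\Big(1-\frac1{2n}\Big)|L|^2+(1-g)^2. \tag{11}$$
The same algebraic inequality gives
$$|A\nabla v|^2\le\frac{n-1}n|A|^2f^2. \tag{12}$$

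Consider Reilly's vector field
$$Y=\nabla^2v(\nabla v)-(\Delta v)\nabla v=L\nabla v+\frac{n-1}ng\nabla v.$$
The Bochner formula and the Gauss equation $\operatorname{Ric}=-A^2$ give
$$\operatorname{div}Y=|\nabla^2v|^2-(\Delta v)^2+\operatorname{Ric}(\nabla v,\nabla v)=|L|^2-\frac{n-1}ng^2-|A\nabla v|^2.$$
On $\Gamma$ we have $f=-v_\mu$ and $\Delta v=\nabla^2v(\mu,\mu)+kv_\mu$, so $Y\cdot\mu=-kf^2$. Integrating $\operatorname{div}(\eta^2Y)$ yields
$$\int_\Gamma k\eta^2f^2=\int_\Sigma\eta^2\Big(\frac{n-1}ng^2-|L|^2+|A\nabla v|^2\Big)-2\int_\Sigma\eta\nabla\eta\cdot Y.$$

Insert this into (8) with $\phi=\eta f$. Since $|\nabla f|\le|L|+1$ and $|Y|\le(|L|+1)f$, the terms containing $\nabla\eta$ are at most
$$f^2|\nabla\eta|^2+4\eta(|L|+1)f|\nabla\eta|\le\frac1{4n}\eta^2|L|^2+(1+16n)f^2|\nabla\eta|^2+4f|\nabla\eta|.$$
Using (10)–(12), we obtain
$$Q(\eta f)+\frac1{4n}\int_\Sigma\eta^2|L|^2+\frac1n\int_\Sigma\eta^2|A|^2f^2+\frac1s\int_\Gamma H\eta^2f^2\le\frac{n-1}n|\Sigma|+\int_\Sigma(1-g)^2+C\sqrt\varepsilon. \tag{13}$$
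The divergence theorem and (10) also give
$$\int_\Gamma\eta f=\int_\Sigma\eta g-\int_\Sigma\nabla\eta\cdot\nabla v\longrightarrow\int_\Sigma g\qquad(\varepsilon\to0). \tag{14}$$

*Step 4: the limit.* Choose $g=g_i$ equal to $1$ on an exhausting sequence of compact subsets of $\Sigma^\circ$. The corresponding solutions converge to $u$ in $H_0^1$. By elliptic estimates, they also converge in $C^2_{\rm loc}(\Sigma^\circ)$ and in $C^1_{\rm loc}(\Sigma)$.

For each $i$, choose $\varepsilon_i<1/i$ so small that the term $C\sqrt{\varepsilon_i}$ in (13) and the error in (14) are less than $1/i$. By Fatou's lemma, the functions $\eta_{\varepsilon_i}f_i$ have the asserted limits. They are nonnegative, Lipschitz and compactly supported in $\Sigma$. Approximating each in $H^1$ by nonnegative smooth functions with support in a fixed compact set gives the $\phi_i$. ∎

**Lemma 7.** *If $\Theta=0$, then $H=0$ on $\Gamma$, and each component of $\Sigma^\circ$ has the form $\mathbb B\setminus Z$ for an open round $n$-ball $\mathbb B$ in a hyperplane. Moreover, $\partial\mathbb B\subset\overline\Gamma$, and $N=\sigma\nu-s\mu$ along all of $\partial\mathbb B$.*

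*Proof.* Since $u>0$ on $\Sigma^\circ$, we have $A=0$. Also $\nabla^2u=-\mathrm{Id}/n$. So a component $\Sigma'$ is an open subset of a hyperplane, and $u=(r^2-|x-c|^2)/(2n)$ on it for some $c$ in that hyperplane. Thus $\Sigma'$ lies in the $n$-ball $\mathbb B$ with centre $c$ and radius $r$.

Any point of $\overline{\Sigma'}\setminus(\Sigma'\cup Z)$ lies in $\Gamma$. There $u=0$, so the point lies on $\partial\mathbb B$. Hence $\Sigma'$ is open and closed in $\mathbb B\setminus Z$, which is connected because $\mathcal H^{n-1}(Z)=0$. It follows that $\Sigma'=\mathbb B\setminus Z$ and $\partial\mathbb B\setminus Z\subset\Gamma$.

The claims about $\partial\mathbb B$ follow by density. Finally, $|\nabla u|=r/n>0$ on $\partial\mathbb B\setminus Z$, so $H=0$ on $\Gamma$. ∎

## 4. Monotonicity

For each $\sigma\in(0,1)$, choose a minimizer $G_\sigma$, with associated sets $\Sigma_\sigma,\Gamma_\sigma,Z_\sigma,T_\sigma$ and deficit $\Theta_\sigma$. Set $\Theta_\sigma=0$ if $\Sigma_\sigma=\emptyset$. Put
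$$a(\sigma)=|\Sigma_\sigma|,\qquad\tau(\sigma)=\tau(G_\sigma),\qquad j(\sigma)=a(\sigma)+\sigma\tau(\sigma),$$
$$\mathfrak m(\sigma)=\sqrt{1-\sigma^2}\,\Big(\frac{a(\sigma)}{\omega_n}\Big)^{\frac{n-1}n}.$$
For $n=2$, $\mathfrak m$ is the free energy mass of [EK2].

**Proposition 8.** *The function $\mathfrak m$ is nondecreasing on $(0,1)$. If it is constant, then $\tau$ is continuous and $\Theta_\sigma=0$ for every $\sigma$.*

*Proof.* The function $j=\min J_\sigma$ is concave, and $\tau(\sigma)$ is a supergradient at $\sigma$. So $\tau$ is nonincreasing and $j$ is a primitive of $\tau$. For $\sigma<\sigma'$, minimality gives
$$a(\sigma')-a(\sigma)\ge\sigma\big(\tau(\sigma)-\tau(\sigma')\big)\ge0,$$
so $a$ is nondecreasing.

Suppose $\tau$ is differentiable at $\sigma$. Then $a'=-\sigma\tau'$ there, and
$$j(\sigma+h)=j(\sigma)+h\tau(\sigma)+\tfrac12h^2\tau'(\sigma)+o(h^2).$$
For $c,h>0$ we have $j(\sigma+h)\le J_{\sigma+h}(G_\sigma^{ch})$. By (7), this implies
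$$\tau'(\sigma)\le c^2Q(\phi)-\frac{2c}s\int_\Gamma\phi\qquad\text{for all }0\le\phi\in C_c^\infty(\Sigma_\sigma).$$
Take $c=\frac n{(n-1)s}$ and apply Proposition 6. We obtain
$$a'(\sigma)\ge\frac n{n-1}\,\frac{\sigma}{1-\sigma^2}\,a(\sigma)+\sigma c^2\Theta_\sigma. \tag{15}$$
This also holds, trivially, if $\Sigma_\sigma=\emptyset$.

Thus (15) holds almost everywhere. The singular part of the distributional derivative of $a$ is nonnegative. Hence $(1-\sigma^2)^{n/(2n-2)}a$ is nondecreasing, and so is $\mathfrak m$.

If $\mathfrak m$ is constant, then $a$ is smooth and $\tau=(j-a)/\sigma$ is continuous. So $j$ is $C^1$, and hence so is $\tau$. Then (15) holds at every $\sigma$ and forces $\Theta_\sigma=0$. ∎

## 5. Proof of the inequality

### 5.1. The case $a\equiv0$

In this case $\alpha=0$. Since $M$ is connected, $G_\sigma=M$ for all $\sigma$. So $\Omega=M$, $H\ge0$ on $S$, and $S\setminus S_\infty$ is bounded.

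Let $0\le\phi\in C_c^\infty(S)$. Compare $M$ with the set obtained by removing the layer between $S$ and its normal graph of height $\varepsilon\phi$, and let $\sigma\to1$. This shows that passing to the normal graph does not decrease area. Hence $\int_SH\phi\le0$, and so $H\equiv0$.

The minimal hypersurface $S$ has density one at infinity because $\nabla\psi\to0$. By the monotonicity formula it is a hyperplane, and $m=0$. This proves Theorem 1 in this case.

**For the rest of the proof of Theorem 1, assume that $a(\sigma_0)>0$ for some $\sigma_0\in(0,1)$.**

### 5.2. The limit $\sigma\to1$

**Lemma 9.** *For every compact $K_0\subset S$, we have $\overline{T_\sigma}\subset S_\infty\setminus K_0$ for all $\sigma$ close to $1$.*

*Proof.* Write $G_0=G_{\sigma_0}$. Since $\Gamma_{\sigma_0}\ne\emptyset$, there is a small open ball $O\subset S$ with $\overline O\cap\overline{G_0}=\emptyset$. Choose a compact connected smooth domain $K\subset S$ whose interior contains $K_0$, $\overline O$, and the bounded set $(S\cap\overline{G_0})\setminus S_\infty$.

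Take a Morse function $\rho$ on $K$ that is positive in the interior and vanishes on $\partial K$ with nonzero gradient. After composing with a diffeomorphism supported in the interior of $K$, we may assume that its finitely many critical points lie in $O$. For large $\Lambda$, the function $h=\exp(\Lambda\rho)-1$ satisfies
$$\Delta_Sh>0\quad\text{and}\quad\nabla^Sh\ne0\qquad\text{on }K\setminus O.$$
Extend $h$ to be constant along normals, and put
$$V=\{x+tN(x):x\in K,\ 0<t<\varepsilon h(x)\},\qquad X=\frac{\bar\nabla d-\varepsilon\bar\nabla h}{\sqrt{1+\varepsilon^2|\bar\nabla h|^2}}.$$
The field $X$ is the outer unit normal of $V$ on $M\cap\partial V$.

For small $\varepsilon$, every point of $\overline V\cap\overline{G_0}$ projects to a point of $K\setminus O$ at which $H\ge0$. This follows from Lemma 4 and compactness. By (1), on $\overline V\cap\overline{G_0}$,
$$\operatorname{div}X=\bar\Delta d-\varepsilon\Delta_Sh+O(\varepsilon^2)<0$$
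if $\varepsilon$ is small enough. Fix such an $\varepsilon$. Then $X\cdot N\le\sigma_1$ on $K\setminus O$ for some $\sigma_1<1$.

Let $\sigma>\max(\sigma_0,\sigma_1)$. By Lemma 5, $G=G_\sigma\cap G_0$ minimizes $J_\sigma$ and has trace $T_\sigma$. By (2), $J_\sigma(G\setminus V)<J_\sigma(G)$ unless $|G\cap V|=0$. So the open set $T_\sigma$ misses the interior of $K$. Since also $T_\sigma\subset\overline{G_0}$, the lemma follows. ∎

**Proposition 10.** $\displaystyle\lim_{\sigma\to1}\mathfrak m(\sigma)\le m$.

*Proof.* Take $\sigma$ close to $1$ and drop it from the notation.

Since $\mathcal H^{n-1}(Z)=0$ and (5) holds, there are cutoffs $\eta$ vanishing near $Z$ and tending to $1$ off $Z$, whose gradients tend to zero in $L^1(\Sigma)$ and in $L^1(S)$. Let $\tilde N$ be a smooth extension of $N$. By (6),
$$s\int_\Gamma\eta=-\int_\Sigma\operatorname{div}_\Sigma(\eta\tilde N),$$
so $|\Gamma|<\infty$. The same cutoffs justify the divergence theorem on $\Sigma$ and on bounded parts of $T$.

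On $\Sigma$ we have $\Delta z=0$, so $\int_\Gamma\mu\cdot e=0$. On $T\subset S_\infty$ we have $\Delta_Sz=H\,N\cdot e\ge0$. Integrate this over $T\cap\{|y|<r\}$ and let $r\to\infty$. By (6),
$$n\omega_nm\ge\int_\Gamma\xi\cdot e=s\int_\Gamma\nu\cdot e.$$
On $\Gamma$ we have $|\nu-N|^2=2(1-\sigma)$, and $N\to e$ uniformly as $\sigma\to1$ by Lemma 9. Therefore
$$n\omega_nm\ge(1-o(1))\,s\,|\Gamma|. \tag{16}$$

Let $\pi(y,z)=y$ and $U=\mathbb R^n\setminus\pi(T)$. The set $U$ is bounded, and $|U|\to\infty$ by Lemma 9. Since $\partial U\subset\pi(\Gamma\cup Z)$, the Euclidean isoperimetric inequality gives
$$|\Gamma|\ge n\omega_n^{1/n}|U|^{(n-1)/n}. \tag{17}$$
Finally, $J_\sigma(G_\sigma)\le J_\sigma(\mathcal E)$ and $\nabla\psi\to0$ give
$$a(\sigma)\le P(\mathcal E;M)+\int_U\sqrt{1+|\nabla\psi|^2}=(1+o(1))|U|. \tag{18}$$
Combining (16)–(18) proves the claim. ∎

Since $a\ge\alpha$, Propositions 8 and 10 give
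$$\Big(\frac\alpha{\omega_n}\Big)^{\frac{n-1}n}\le\lim_{\sigma'\to0}\mathfrak m(\sigma')\le\mathfrak m(\sigma)\le m\qquad(0<\sigma<1). \tag{19}$$
This is the inequality of Theorem 1. It also gives $m\ge\mathfrak m(\sigma_0)>0$. So equality with $\alpha=0$ occurs only in the case of §5.1, where $S$ is a hyperplane.

## 6. Rigidity

Assume that equality holds in Theorem 1 with $\alpha>0$. By (19), $\mathfrak m\equiv m$. By Proposition 8, $\tau$ is continuous and Lemma 7 applies for every $\sigma$. The radii $r_i$ of the balls forming $\Sigma_\sigma$ satisfy
$$\sum_i\big(s\,r_i^{n-1}\big)^{\frac n{n-1}}=m^{\frac n{n-1}}. \tag{20}$$
For any one of these balls $\mathbb B$, with radius $r$ and normal $\nu$, (6) gives
$$\int_{\partial\mathbb B}\xi=n\omega_n\,s\,r^{n-1}\,\nu. \tag{21}$$

*Step 1: $H=0$ on every $T_\sigma$.* Otherwise $H>0$ on a small ball $O\subset T_{\sigma_1}$ for some $\sigma_1$. By Lemma 7, $O$ misses every $\Gamma_\sigma$. Since $O\setminus Z_\sigma$ is connected, $|O\cap T_\sigma|$ is either $0$ or $|O|$. By Lemma 5,
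$$\big||O\cap T_\sigma|-|O\cap T_{\sigma'}|\big|\le|\tau(\sigma)-\tau(\sigma')|.$$
So $|O\cap T_\sigma|$ is continuous in $\sigma$, and hence constant. But it equals $|O|$ at $\sigma_1$ and vanishes near $\sigma=1$ by Lemma 9. This is a contradiction.

*Step 2: the end is a catenoid.* By Step 1, the graph of $\psi$ is minimal over $\{|y|>R\}$ for some large $R$. Take $\sigma$ close to $1$ and a ball $\mathbb B$ of $\Sigma_\sigma$. By Lemma 9, $\partial\mathbb B$ lies in this graph and $\nu\cdot e>0$.

The ellipsoid $\pi(\partial\mathbb B)$ encloses either all or none of $\{|y|\le R\}$. Since $z$ is harmonic on the graph, the vertical component of (21) is $0$ or $\pm n\omega_nm$. It is positive, so $s\,r^{n-1}\,\nu\cdot e=m$. By (20), $\nu=e$ and $s\,r^{n-1}=m$.

Along its horizontal sphere of radius $r$, the half-catenoid $\mathcal C_m^+$ has unit normal $\sigma e-s\,y/|y|$, precisely because $s\,r^{n-1}=m$. So, after a translation, $S$ and $\mathcal C_m^+$ are tangent along $\partial\mathbb B$. Minimal hypersurfaces are real analytic. By uniqueness in the Cauchy–Kovalevskaya theorem and analytic continuation, the end of $S$ lies in $\mathcal C_m^+$.

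*Step 3: $\mathcal C_m^+\subset S$.* Now let $\sigma\in(0,1)$ be arbitrary, and let $T^\infty$ be the component of $T_\sigma$ containing the end. By Steps 1 and 2 and analyticity, $T^\infty\subset\mathcal C_m$.

Since $S\setminus Z_\sigma$ is connected and $\Gamma_\sigma\ne\emptyset$, the closure of $T^\infty$ meets $\Gamma_\sigma$. So for some ball $\mathbb B$ of $\Sigma_\sigma$, an open part of $\partial\mathbb B$ lies in $\mathcal C_m$, with $\xi=\sigma\mu+s\nu$ tangent to $\mathcal C_m$. By analyticity, this holds along all of $\partial\mathbb B$.

A closed connected embedded hypersurface of $\mathcal C_m\cong\mathbb S^{n-1}\times\mathbb R$ either bounds a compact region or separates the two ends. The coordinate functions are harmonic on $\mathcal C_m$, so the flux (21) is $0$ or $\pm n\omega_nm\,e$. It is nonzero. Hence $\mathbb B$ is horizontal and $s\,r^{n-1}=m$. By (20) there is no other ball, so $\overline{\Sigma_\sigma}=\overline{\mathbb B}$.

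The set $T^\infty$ is now open and closed in $\mathcal C_m\setminus\partial\mathbb B$, so it is the part of $\mathcal C_m$ above $\partial\mathbb B$. The conormal $\xi$ points into this part and has radial component $\sigma>0$. Therefore $\partial\mathbb B$ lies in the upper half of the catenoid. As $\sigma\to0$, we have $r^{n-1}=m/s\to m$. Thus $\mathcal C_m^+\subset S$.

*Step 4: $\mathcal R_m\subset\Omega$.* Let $\mathcal R^\sigma$ be the part of $\mathcal R_m$ above $\mathbb B$. The hypersurface $S$ coincides with $\mathcal C_m$ near $\mathcal C_m\cap\{z>0\}$, and $S\cap\mathbb B\subset Z_\sigma$. Hence $S\cap\mathcal R^\sigma$ is an open and closed proper subset of the connected set $S\setminus Z_\sigma$, and so it is empty.

The connected set $\mathcal R^\sigma$ therefore misses $\partial G_\sigma$. It meets $G_\sigma$, so $\mathcal R^\sigma\subset G_\sigma\subset\Omega$. Letting $\sigma\to0$ completes the proof of Theorem 1. ∎

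**Proof of Theorem 2.** By Lemma 3, $J_0$ has a minimizer. Let $G$ be any such minimizer. By Lemma 4 and regularity, $\overline{M\cap\partial G}$ is a compact free boundary minimal hypersurface in $\overline\Omega$, with singular set of dimension at most $n-7$. It is therefore contained in $D$. Since $\Omega$ is connected, $G=\Omega$.

So $\Omega$ is the unique minimizer of $J_0$, and $\alpha=|D|$. Theorem 1 gives the inequality.

If equality holds, then after a translation $\mathcal R_m\in\mathcal G$ and
$$P(\mathcal R_m;M)\le\omega_nm^{n/(n-1)}=\alpha.$$
By uniqueness, $\Omega=\mathcal R_m$, and $D$ is its neck disc. Conversely, the neck disc of $\mathcal C_m$ has area $\omega_nm^{n/(n-1)}$, so this configuration gives equality. ∎

## References

[ABL] S. Almaraz, E. Barbosa, L. L. de Lima, *A positive mass theorem for asymptotically flat manifolds with a non-compact boundary*, Comm. Anal. Geom. 24 (2016).

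[B] H. Bray, *The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature*, thesis, Stanford University, 1997.

[BZ] Y. Bi, J. Zhu, *Riemannian Penrose inequality in all dimensions*, arXiv:2605.00680.

[CEL] O. Chodosh, N. Edelen, Chao Li, *Improved regularity for minimizing capillary hypersurfaces*, Ars Inven. Anal. (2025), Paper No. 2; arXiv:2401.08028.

[DM] G. De Philippis, F. Maggi, *Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law*, Arch. Ration. Mech. Anal. 216 (2015); arXiv:1402.0549.

[EK1] M. Eichmair, T. Koerber, *Doubling of asymptotically flat half-spaces and the Riemannian Penrose inequality*, Comm. Math. Phys. 400 (2023).

[EK2] M. Eichmair, T. Koerber, *The Penrose inequality in extrinsic geometry*, arXiv:2411.02113.

[Gr] M. Grüter, *Optimal regularity for codimension one minimal surfaces with a free boundary*, Manuscripta Math. 58 (1987).

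[K] T. Koerber, *The Riemannian Penrose inequality for asymptotically flat manifolds with non-compact boundary*, arXiv:1909.13283.

[La] M. Lai, *Overdetermined boundary problems for maximal graphs*, arXiv preprint, November 2026.

[Li] Caiyan Li, *A horizon-free extrinsic Penrose inequality*, arXiv:2608.26565.

[M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

[Re] R. Reilly, *Applications of the Hessian operator in a Riemannian manifold*, Indiana Univ. Math. J. 26 (1977).

[Ro] A. Ros, *Compact hypersurfaces with constant higher order mean curvatures*, Rev. Mat. Iberoamericana 3 (1987).

[RS] A. Ros, R. Souam, *On stability of capillary surfaces in a ball*, Pacific J. Math. 178 (1997).

[SY] R. Schoen, S.-T. Yau, *Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature*, Comment. Math. Helv. 51 (1976).

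[V] A. Volkmann, *Free boundary problems governed by mean curvature*, thesis, Freie Universität Berlin, 2015.

[W] H. Weinberger, *Remark on the preceding paper of Serrin*, Arch. Ration. Mech. Anal. 43 (1971).
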